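\documentclass[12pt,a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prop}[thr]{Proposition}
\newtheorem*{property*}{Property E}
\theoremstyle{remark}
\newtheorem{rem}[thr]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\gen}{\mathcal{A}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Estimates of Green functions for symmetric L\'evy processes of
positive order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_t$ be a symmetric L\'evy process in $\Rd$ whose characteristic
exponent satisfies a weak lower scaling condition, uniformly in the
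direction. The L\'evy measure is otherwise arbitrary, so it may be singular
or atomic, and a Gaussian part is allowed. We find sharp two-sided estimates
of the Green function of every bounded $C^{1,\beta}$ domain. They are given
by a sum over chains made of a bounded number of jumps. The same formula
holds in Lipschitz domains if the L\'evy measure charges every cone at all
small scales.

It follows that two such processes with comparable L\'evy measures and
comparable Gaussian parts have comparable Green functions up to the boundary
of a $C^{1,\beta}$ domain. We also determine all symmetric L\'evy processes
whose Green functions of these domains are comparable to those of the
isotropic $\alpha$-stable process or of Brownian motion. For Lipschitz
domains we prove comparability for perturbations of the fractional Laplacian
which are of lower order only on the level of symbols.
\end{abstract}

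\section{Introduction}

This paper is about the Green function $G_D$ of a bounded domain (a connected
open set) $D\subset\Rd$ for a symmetric L\'evy process $X_t$ with
characteristic exponent
\[\psi(\xi)=\xi\cdot A\xi+\int_{\Rd}(1-\cos\xi\cdot z)\,\nu(dz).\]
We ask how $G_D$ depends on the L\'evy measure $\nu$, and when two processes
have comparable Green functions.

Sharp estimates in $C^{1,1}$ domains are due to Zhao \cite{Zh} for Brownian
motion, and to Kulczycki \cite{Ku} and Chen and Song \cite{CS1} for the
isotropic stable process. Lipschitz domains were treated in \cite{B2} and
\cite{J}. Ryznar \cite{R} showed that the relativistic process has the same
estimates as the stable one (see also \cite{CS2}). Our starting point is the
paper of Grzywny and Ryznar \cite{GR1}. They proved such comparability in
Lipschitz domains when $\nu$ differs from the stable L\'evy measure by a
finite measure whose density is $O(|z|^{\varrho-d})$ near the origin and
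bounded away from it. Related results were obtained by Kim and Lee
\cite{KL}. The theory was later extended to subordinate Brownian motions,
unimodal processes and kernels comparable to theirs
(\cite{CKSV}, \cite{KSV}, \cite{KM}, \cite{CKS}, \cite{BGR2}, \cite{GKK}).
In these works the jumps have a density controlled by a radial function.

Much less is known without such control. Bogdan and Sztonyk \cite{BS} studied
anisotropic stable processes, for which the potential kernel can be infinite
off the diagonal and the Harnack inequality can fail. Estimates up to the
boundary are available for processes jumping along the coordinate axes
(\cite{KW}, \cite{CHZ}). Recently Grube and Ros-Oton \cite{GRO} established
optimal boundary regularity and the Hopf lemma for all symmetric L\'evy
operators with $\psi(\xi)\approx|\xi|^\alpha$, $0<\alpha<2$. This determines
the decay of $\int G_D(x,y)dy$, but not the size of $G_D(x,y)$. We estimate
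$G_D(x,y)$ itself for a larger class, defined by the first of the following
conditions. The second one is used only for Lipschitz domains.
\begin{description}
\item[P] (Positive order.) $\psi\not\equiv0$, and there are $a,c>0$ such that
\[\psi(\eta)\ge c\,(|\eta|/|\xi|)^{a}\,\psi(\xi),\qquad 1\le|\xi|\le|\eta|.\]
\item[C] For every nonempty open cone $\Gamma$ with vertex $0$,
$\liminf_{r\to0}\Phi(r)\nu_r(\Gamma)>0$.
\end{description}
Here $\nu_r$ is the restriction of $\nu$ to $\{|z|>r\}$ and
\[\frac1{\Phi(r)}=\frac{\tr A}{r^2}
+\int_{\Rd}\Big(1\wedge\frac{|z|^2}{r^2}\Big)\nu(dz).\]

By a \emph{scale} we mean a number $2^j$, $j\in\mathbb Z$. All sums over
$r,s,\rho$ run over scales. Let $\tau_D$ be the first exit time from $D$, let
$\delta_D(x)=\dist(x,D^c)$, and put
\[w_r(x)=\frac{E^x[\tau_D\wedge\Phi(r)]}{\Phi(r)},\qquad
g_r(x,y)=\frac{\Phi(r)}{r^d}\,w_r(x)\,w_r(y)\,\ind_{\{|x-y|<r\}}.\]
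Thus $g_r$ vanishes outside $D\times D$. For kernels $U,U'\ge0$ and a measure
$\mu$ we write
\[(U\mu\,U')(x,y)=\int\!\!\int U(x,u)\,U'(u+z,y)\,\mu(dz)\,du .\]
Let $R$ be the smallest scale larger than $\diam D$. We define
\[K_0=\sum_{r\le R}g_r,\qquad
K_k=\sum_{r_0,\dots,r_k\le R}
g_{r_0}\,\nu_{r_0\vee r_1}\,g_{r_1}\cdots\nu_{r_{k-1}\vee r_k}\,g_{r_k}.\]
The kernel $K_k$ describes chains in $D$ in which $k$ jumps alternate with
local moves, each jump being longer than the two moves next to it. Our main
result is the following.

\begin{thr}\label{main1}
Let $d\ge1$ and let $X_t$ satisfy \textbf{P}. Assume that either
\begin{itemize}
\item[(i)] $D$ is a bounded $C^{1,\beta}$ domain, $0<\beta\le1$, or
\item[(ii)] $D$ is a bounded Lipschitz domain and \textbf{C} holds.
\end{itemize}
Put $N=\lfloor d/a\rfloor+1$. There is $C=C(X,D)$ such that for all
$x,y\in D$,
\[C^{-1}\sum_{k=0}^{N(N+2)}K_k(x,y)\le G_D(x,y)\le
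C\sum_{k=0}^{N(N+2)}K_k(x,y).\]
In case (i) we have, uniformly in $x\in D$ and $r\le R$,
\begin{equation}\label{wsmooth}
w_r(x)\approx1\wedge\sqrt{\Phi(\delta_D(x))/\Phi(r)}.
\end{equation}
\end{thr}

Both sides may be infinite off the diagonal, and the theorem says exactly
where. In case (i) the estimate is explicit in terms of $A$, $\nu$ and $D$.
Some condition is needed in (ii): for Brownian motion in a planar sector of
angle less than $\pi/2$, the Green function decays at the vertex faster than
$E^x\tau_D$, so the lower bound fails.

The first consequence is a nonlocal counterpart of the comparison theorem of
Hueber and Sieveking \cite{HS} for second order operators.

\begin{thr}\label{main2}
Let $X_t$ satisfy \textbf{P}, and let $Y_t$ be a symmetric L\'evy process with
$\psi^Y(\xi)\approx\psi^X(\xi)$ for $|\xi|\ge1$ and $\nu^Y\le c\,\nu^X$. Then
$G^Y_D\le C\,G^X_D$ on $D\times D$ for every bounded $C^{1,\beta}$ domain $D$.
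In particular, if $\nu^Y\approx\nu^X$, and $A^Y\approx A^X$ as quadratic
forms, then $G_D^Y\approx G_D^X$.
\end{thr}

Next we solve the comparison problem of \cite{R} and \cite{GR1} for smooth
domains, with no prior assumption on the symmetric process. The tilde refers
to the process $\til X_t$ with exponent $|\xi|^\alpha$, which is a Brownian
motion if $\alpha=2$. The existence of $G_D$ is a part of statements (a) and
(b).

\begin{thr}\label{main3}
Let $d\ge2$, $0<\alpha\le2$ and $\alpha<d$. For any symmetric L\'evy process
$X_t$ the following are equivalent.
\begin{itemize}
\item[(a)] $G_D\approx\til G_D$ for every bounded $C^{1,\beta}$ domain $D$.
\item[(b)] $G_D\approx\til G_D$ for every ball $D$.
\item[(c)] $\psi(\xi)\approx|\xi|^\alpha$ for $|\xi|\ge1$, and for every
$M>0$,
\[\sup_{0<|v|<M}\;|v|^d\int_{B(v,|v|/2)}|v-z|^{\alpha-d}\,\nu(dz)<\infty.\]
\end{itemize}
\end{thr}

For instance, adding the surface measure of a sphere to $\til\nu$ preserves
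the Green function estimates if and only if $\alpha>1$. The integral in (c) is
akin to the one in the relative Kato condition, by which \cite{BS}
characterizes the Harnack inequality for stable processes. A version for
general $\Phi$ is given in Proposition \ref{kato}.

In Lipschitz domains the rate of decay at the boundary depends on the process,
and we ask for closer symbols. The next theorem contains the two main theorems
of \cite{GR1} for $d\ge2$. It requires neither that $\nu-\til\nu$ be finite
nor that $\nu$ have a density.

\begin{thr}\label{main4}
Let $d\ge2$, $0<\alpha<2$, and let $D$ be a bounded Lipschitz domain. Assume
that $\psi(\xi)=|\xi|^\alpha+O(|\xi|^{\alpha-\varrho})$ as $|\xi|\to\infty$,
where $\varrho>0$. Then $E^x\tau_D\approx E^x\til\tau_D$ on $D$. Moreover,
there is $\eta=\eta(D,\alpha)>0$ such that $G_D\approx\til G_D$ whenever
\begin{equation}\label{frostman}
\nu(B(v,r))\le c\,|v|^{-\alpha}(r/|v|)^{d-\eta},\qquad 0<2r\le|v|<\diam D.
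\end{equation}
\end{thr}

As in \cite{R} and \cite{GR1}, we split off a compound Poisson process. We do
it at the scale $r$ which matches the time $t\approx\Phi(r)$, a device used
for free densities in \cite{Pi} and \cite{BS}. The new point is a reduction of
the resulting series. The contribution of an arbitrary path is charged to a
chain of at most $N$ of its jumps, viewed at a larger scale, and this chain is
then pushed into $D$ along an interior cone. No Harnack inequality or boundary
Harnack principle for $X_t$ is used. Describing the boundary decay by survival
probabilities follows \cite{BGR1}, and the use of the renewal function in
\eqref{wsmooth} follows \cite{KSV} and \cite{BGR3}. The decay rate in
\eqref{wsmooth} is known for $\psi\approx|\xi|^\alpha$ from \cite{GRO}; for
unimodal processes see \cite{BGR3} and \cite{U}. We give a short proof in the
form we need. Processes of order zero, some of which are treated in \cite{KM},
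are not covered here.

Section 2 contains the estimates for truncated processes and for the weights
$w_r$. In Section 3 we prove the lower bound, then the upper bound, and then
the three comparison theorems.

\section{Preliminaries}

Constants $c,C$ are positive and finite. They may depend on the process, on
$D$ and on the indicated parameters, but never on points or scales. We write
$f\approx g$ if $cg\le f\le Cg$. Every nonzero symmetric L\'evy process
satisfies
\begin{equation}\label{pruitt}
\nu\{|z|\ge r\}\le\frac1{\Phi(r)}\approx\sup_{|\xi|\le1/r}\psi(\xi),\qquad
E^x\tau_{B(x,r)}\le C\Phi(r),\qquad r>0,
\end{equation}
see \cite{G} and \cite{Pr}. The function $\Phi(r)$ is nondecreasing and
$\Phi(r)/r^2$ is nonincreasing.

Unless stated otherwise, we assume \textbf{P}. The zeros of $\psi$ form a
group, so $\psi(\xi)\to\infty$ at infinity and $\psi>0$ off the origin. Hence
\textbf{P} and \eqref{pruitt} give $\psi(\xi)\approx1/\Phi(1/|\xi|)$ for
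$|\xi|\ge1$, and
\begin{equation}\label{scaling}
c\,(s/r)^a\le\Phi(s)/\Phi(r)\le(s/r)^2,\qquad0<r\le s\le1 .
\end{equation}
A dilation by a power of two preserves \textbf{P} and \textbf{C}, and it
multiplies $G_D$ and all $K_k$ by the same constant. Therefore we assume that
$D$ is a bounded Lipschitz domain with $R=1$. In particular $\diam D<1$ and
$g_1(x,y)=\Phi(1)w_1(x)w_1(y)$.

For a scale $r\le1$ let $X^r_t$ be the process $X_t$ with the jumps longer
than $r$ removed. Let $\psi_r$ be its exponent. If $Z=X$ or $Z=X^r$, then for
every $s>0$ and every stopping time $\sigma$ of finite mean,
\begin{equation}\label{dynkin}
P^x(|Z_\sigma-x|\ge s)\le C\,E^x\sigma/\Phi(s).
\end{equation}
This is Dynkin's formula for $\chi((\cdot-x)/s)$, where $\chi\ge0$ is smooth,
$\chi(0)=0$ and $\chi=1$ outside $B(0,1)$.

\begin{lem}\label{free}
We have $\psi_r(\xi)\approx\psi(\xi)$ for $|\xi|\ge1/r$. The process $X^r_t$
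has smooth densities $f_r(t,\cdot)$, and for $0<t\le\Phi(r)$,
\[E^0e^{2|X^r_t|/r}\le C,\qquad
f_r(t,x)\le Cr^{-d}(\Phi(r)/t)^{d/a}e^{-|x|/r}.\]
Moreover, $f_r(\Phi(r),x)\ge cr^{-d}$ for $|x|\le cr$.
\end{lem}

\begin{proof}
Clearly $\psi-2/\Phi(r)\le\psi_r\le\psi$. Fix an integer $M$ such that
$\psi(M\xi)\ge4/\Phi(r)$ whenever $r\le1$ and $|\xi|\ge1/r$. For such $\xi$,
\[M^2\psi_r(\xi)\ge\psi_r(M\xi)\ge\psi(M\xi)/2\ge c\,\psi(\xi)
\ge c\,|r\xi|^a/\Phi(r).\]
Also $\psi_r(\xi)\le|r\xi|^2/\Phi(r)$ for all $\xi$. Fourier inversion yields
\[f_r(t,\cdot)\le Cr^{-d}(\Phi(r)/t)^{d/a},\quad
f_r(\Phi(r),0)\ge cr^{-d},\quad |\nabla f_r(\Phi(r),\cdot)|\le Cr^{-d-1},\]
which proves the last claim. The bound for the exponential moment follows from
\[\log E^0e^{\lambda\cdot X^r_t}=t\Big(\lambda\cdot A\lambda+
\int_{|z|\le r}(\cosh\lambda\cdot z-1)\nu(dz)\Big)\le C,
\qquad|\lambda|\le2d/r.\]
Finally, $f_r(t,x)\le2\,P^0(|X^r_{t/2}|\ge|x|/2)\sup f_r(t/2,\cdot)$.
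\end{proof}

Let $q_r(t,x,y)$ be the transition density of $X^r_t$ killed on leaving $D$.
The killed semigroup $P^D_t$ is strong Feller, since
$P^D_tf=\lim_{s\to0}P_sP^D_{t-s}f$ locally uniformly in $D$ for bounded $f$.
So we may take $q_r$ symmetric, continuous on $D$ in each space variable, and
zero outside $D\times D$. The kernel
\[p_r(t,x,y)=e^{-t\nu_r(\Rd)}q_r(t,x,y)\]
is the transition density of $X_t$ killed on leaving $D$ or at its first jump
longer than $r$. We put $G^r=\int_0^\infty p_r(t)\,dt$. Since $\diam D<1$, we
have $G^1=G_D$.

Let $r\le s\le1$ and $\mu=\nu_r-\nu_s$. Conditioning on the jumps with lengths
in $(r,s]$ gives
\begin{equation}\label{series}
p_s(t)=\sum_{n\ge0}\ \int_{t_0+\dots+t_n=t}
p_r(t_0)\,\mu\,p_r(t_1)\cdots\mu\,p_r(t_n)\,dt_1\dots dt_n .
\end{equation}
This holds at every point of $D\times D$. Indeed, the $n$-th integrand is
continuous in $y$ by the strong Feller property. It is at most
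$C(r,t)(n+1)^{d/a}\mu(\Rd)^n$, because some $t_j$ is at least $t/(n+1)$. So
both sides are continuous in $y$. In particular $p_r\le p_s$ and
\begin{equation}\label{gseries}
G^s=\sum_{n\ge0}G^r(\mu\,G^r)^n .
\end{equation}

The next lemma collects the properties of the weights.

\begin{lem}\label{weights}
Let $x\in D$, $r\le s\le1$ and $0<\eta\le1/2$. Then
\begin{itemize}
\item[(a)] $w_s\le w_r\le\frac{\Phi(s)}{\Phi(r)}w_s$, and
$E^x\tau_D\approx w_1(x)$;
\item[(b)] $w_r(x)\ge c(\eta)$ if $\delta_D(x)\ge\eta r$;
\item[(c)] $c(\eta)\Phi(r)w_r(x)\le E^x[\tau_{D\cap B(x,\eta r)}\wedge\Phi(r)]
\le\int_0^{\Phi(r)}\!\int_{B(x,\eta r)}p_r(t,x,y)\,dy\,dt$;
\item[(d)] $\int_0^{\Phi(r)}\!\int_D p_r(t,x,y)e^{|x-y|/r}dy\,dt
\le C\Phi(r)w_r(x)$.
\end{itemize}
\end{lem}

\begin{proof}
The function $t\mapsto E^x[\tau_D\wedge t]$ is nondecreasing and concave. By
the Markov property, for any open set $U$,
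\begin{equation}\label{cut}
E^x\tau_U\le\big(1+t^{-1}\sup\nolimits_yE^y\tau_U\big)E^x[\tau_U\wedge t].
\end{equation}
This gives (a). Let $\sigma=\tau_{D\cap B(x,\eta r)}\wedge\Phi(r)$, so that
$E^x\sigma\le\Phi(r)w_r(x)$. By \eqref{dynkin},
\[\Phi(r)w_r(x)\le E^x\sigma+\Phi(r)P^x(|X_\sigma-x|\ge\eta r)
\le C(\eta)E^x\sigma.\]
If $\delta_D(x)\ge\eta r$, the left side may be replaced by $\Phi(r)$, which
proves (b). No jump before $\sigma$ is longer than $r$, so (c) follows as
well. For (d) take $\eta=1/2$. The time before $\sigma$ contributes at most
$eE^x\sigma$. If $\sigma<\Phi(r)$ and the killed process is alive at $\sigma$,
then $r/2\le|X_\sigma-x|\le2r$. This has probability at most $Cw_r(x)$, and by
Lemma \ref{free} the remaining time then contributes at most $C\Phi(r)$.
\end{proof}

We use two standard features of bounded Lipschitz domains. First, there are
$r_*,\kappa\in(0,1)$ such that to each $x\in D$ corresponds a unit vector $e$
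with
\begin{equation}\label{cone}
B(u+te,\kappa t)\subset D,\qquad u\in\overline D\cap B(x,r_*),\quad0<t\le r_*.
\end{equation}
Second, if $L\ge1$ and
\begin{equation}\label{pair}
\delta_D(u)\wedge\delta_D(v)\ge r/L,\qquad|u-v|\le3Lr,
\end{equation}
then $u$ and $v$ are joined by a curve of length at most $C(L)r$ on which
$\delta_D\ge r/C(L)$.

\begin{lem}\label{interior}
Fix $L\ge1$. There are times $T_r\approx\Phi(r)$, $r\le1$, such that
\eqref{pair} implies $p_r(T_r,u,v)\ge c(L)r^{-d}$.
\end{lem}

\begin{proof}
Let $\rho\le1$ be a scale and $t=\Phi(\rho)$. Write $f$ and $q$ for the free
and the killed kernels of $X^\rho$ at time $t/2$. From $ff-qq=(f-q)f+q(f-q)$
and symmetry we get
\[f_\rho(t,v-u)-q_\rho(t,u,v)\le
C\rho^{-d}\,P^0\big(\sup\nolimits_{t'\le t}|X^\rho_{t'}|\ge M\rho\big)\]
if $\delta_D(u)\wedge\delta_D(v)\ge M\rho$. Since
$E^0|X^\rho_t|^2\le2\rho^2$, Doob's inequality bounds the probability by
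$2/M^2$. Fix $M$ large. By Lemma \ref{free},
$p_\rho(\Phi(\rho),u,v)\ge c\rho^{-d}$ for such $u,v$, provided
$|u-v|\le c_0\rho$, where $c_0\in(0,1)$ is a constant.

Now assume \eqref{pair}. Take $\rho=\eta r$, with a fixed scale $\eta\le1$ so
small that $\delta_D\ge(M+1)\rho$ on the curve. Choose on the curve points
$u=u_0,\dots,u_m=v$ with $|u_i-u_{i-1}|\le c_0\rho/3$, where $m=m(L)$.
Integrating the Chapman--Kolmogorov equation over the balls
$B(u_i,c_0\rho/3)$ and using $p_r\ge p_\rho$, we obtain the claim with
$T_r=m\Phi(\rho)$.
\end{proof}

The lower bound in Theorem \ref{main1} rests on the following property. It
says that a fixed fraction of the expected lifetime at scale $r$ is spent away
from the boundary.

\begin{property*}
There are $c>0$ and $L\ge1$ such that for $x\in D$ and all scales $r\le1$,
\begin{equation}\label{E}
\int_0^{L\Phi(r)}\!\!\int_{F(x,r)}p_r(t,x,y)\,dy\,dt\ge c\,\Phi(r)w_r(x),
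\end{equation}
where $F(x,r)=\{y\in B(x,Lr):\delta_D(y)\ge r/L\}$.
\end{property*}

It suffices to check \eqref{E} for small $r$, because $p_r$ increases and
$w_r$ decreases with $r$, and $L$ may be enlarged.

\begin{lem}\label{Econe}
Condition \textbf{C} implies Property E.
\end{lem}

\begin{proof}
Take $e$ from \eqref{cone} and let
$\Gamma=\{z\ne0:|z/|z|-e|<\kappa/2\}$. Every such cone contains a member of a
fixed finite family of open cones. So by \textbf{C} and \eqref{scaling} there
is a scale $\eta<1$ such that for small $r$ and $\rho=\eta r$,
\[(\nu_\rho-\nu_r)(\Gamma)\ge c/\Phi(\rho)-1/\Phi(r)\ge1/\Phi(r).\]
Expand $p_r$ in terms of $p_\rho$ by \eqref{series}. Keep only the term $n=1$,
with $t_0,t_1\le\Phi(\rho)$ and with a jump $z\in\Gamma$ made from
$D\cap B(x,\rho/2)$. The jump ends at a point $v$ with
$\delta_D(v)\ge\kappa\rho/2$, and $B(v,\kappa\rho/4)\subset F(x,r)$ if $L$ is
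large. By Lemma \ref{weights}(b),(c), the left side of \eqref{E} is at least
\[c\,\Phi(\rho)w_\rho(x)\cdot\Phi(r)^{-1}\cdot\Phi(\rho)
\ge c\,\Phi(r)w_r(x).\qedhere\]
\end{proof}

For smooth domains we need some fluctuation theory. Let $Y_t$ be a symmetric
L\'evy process on $\mathbb R$ with unbounded exponent $\psi^Y$. Let $V$ be the
suitably normalized renewal function of its ladder height process, with $V=0$
on $(-\infty,0]$. The function $V$ is continuous, nondecreasing and
subadditive. The process $V(Y_{t\wedge\tau_{(0,\infty)}})$ is a martingale
\cite{Si}. By \cite[Proposition 3.5]{GR2} and \cite[Proposition 2.4]{BGR3},
\begin{equation}\label{V}
E^y\tau_{(0,s)}\le V(y)V(s),\qquad
V(s)^{-2}\approx\sup_{|\lambda|\le1/s}\psi^Y(\lambda),
\end{equation}
with absolute constants.

\begin{lem}\label{Esmooth}
If $D$ is a $C^{1,\beta}$ domain, then \eqref{wsmooth} and Property E hold.
\end{lem}

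\begin{proof}
By Lemma \ref{weights} we may assume that $r$ is small and
$\delta=\delta_D(x)<r$. Put $Z=X^r$ and $\phi=\sqrt\Phi$, $\phi(0)=0$. Let
$Q\in\partial D$ be a point nearest to $x$. Then $e=(x-Q)/\delta$ is the inner
normal at $Q$. With $\ell(y)=e\cdot(y-Q)$ and $\omega(y)=C_D|y-Q|^{1+\beta}$,
\begin{equation}\label{flat}
(\ell-\omega)_+\le\delta_D\le(\ell+\omega)_+\quad\text{on }\Rd.
\end{equation}
Let $V$ be the renewal function of $e\cdot Z$. By Lemma \ref{free} and
\eqref{V}, $V\approx\phi$ on $(0,3r]$, uniformly in $e$ and $r$.

Let $\sigma_s$ be the exit time of $Z$ from $B(x,s)\cap\{\ell>-\delta\}$. For
$\delta\le s\le r$, \eqref{V} gives
$E^x\sigma_s\le V(2\delta)V(3s)\le C\phi(\delta)\phi(s)$. Let
$\sigma\le\sigma_r$ be any stopping time. The event $|Z_\sigma-x|\ge s$
implies $|Z_{\sigma_s}-x|\ge s$. Hence, by \eqref{dynkin},
\begin{equation}\label{reach}
E^x\sigma\le C\phi(\delta)\phi(r),\qquad
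P^x(|Z_\sigma-x|\ge s)\le C\phi(\delta)/\phi(s),\quad0<s\le r,
\end{equation}
the case $s<\delta$ being trivial. It follows that
$P^x(|Z_\sigma-Q|>s/2)\le C\phi(\delta)/\phi(s)$ for $s\le4r$. Since
$|Z_\sigma-Q|\le3r$, we get from \eqref{scaling}
\begin{equation}\label{error}
E^x\phi(\omega(Z_\sigma))\le
C\phi(\delta)\sum_{s\le4r}\frac{\phi(C_Ds^{1+\beta})}{\phi(s)}
\le\epsilon_r\,\phi(\delta),\qquad\epsilon_r=Cr^{a\beta/2}.
\end{equation}

We first prove the upper bound in \eqref{wsmooth}. Let
$u(y)=E^y[\tau^Z_D\wedge\Phi(r)]$. For $\eta>0$ put
$M_\eta=\sup_Du/(\phi(\delta_D)+\eta)<\infty$. Take $\sigma=\sigma_r$. Then
$u(x)\le E^x\sigma+E^xu(Z_\sigma)$. If $Z_\sigma\in D\cap B(x,r)$, then
$\ell(Z_\sigma)\le-\delta$, so $\delta_D(Z_\sigma)+\delta\le\omega(Z_\sigma)$
by \eqref{flat}. In this case
\[u(Z_\sigma)\le M_\eta\,\phi(\omega(Z_\sigma))\,(1+\eta/\phi(\delta)).\]
Using $u\le\Phi(r)$ outside $B(x,r)$, together with \eqref{reach} and
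\eqref{error}, we obtain
\[u(x)\le C\phi(\delta)\phi(r)+\epsilon_rM_\eta(\phi(\delta)+\eta).\]
This is trivially true also when $\delta_D(x)\ge r$. So
$M_\eta\le C\phi(r)+\epsilon_rM_\eta$. For small $r$ we may let $\eta\to0$ and
conclude that $u(x)\le C\phi(\delta)\phi(r)$. Now Lemma \ref{weights}(c) gives
$w_r(x)\le C\phi(\delta)/\phi(r)$.

Next let $\sigma$ be the exit time of $Z$ from $D\cap B(x,r)\cap\{\ell>0\}$.
By optional stopping, $V(\delta)=E^xV(\ell(Z_\sigma))$. By \eqref{flat},
$V(\ell)\le V(\delta_D)\ind_{\{\ell>0\}}+V(\omega)$. Hence \eqref{error}
yields, for small $r$,
\[c\,\phi(\delta)\le E^x\big[\phi(\delta_D(Z_\sigma));\,|Z_\sigma-x|\ge r\big].\]
Here $\phi(\delta_D(Z_\sigma))\le3\phi(r)$. By \eqref{reach}, the event
$\delta_D(Z_\sigma)<2r/L$ contributes at most $CL^{-a/2}\phi(\delta)$, and the
event $\sigma>(L-1)\Phi(r)$ at most $C\phi(\delta)/(L-1)$. So for a fixed
large $L$,
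\[P^x\big(\sigma\le(L-1)\Phi(r),\ \delta_D(Z_\sigma)\ge2r/L\big)
\ge c\,\phi(\delta)/\phi(r).\]
On this event $\sigma<\tau^Z_D$ and $B(Z_\sigma,r/L)\subset F(x,r)$. Apply
Lemma \ref{weights}(b),(c) at $Z_\sigma$, and note that
$e^{-L}q_r\le p_r\le q_r$ up to time $L\Phi(r)$. We find that the left side of
\eqref{E} is at least $c\,\Phi(r)\phi(\delta)/\phi(r)$. In view of the upper
bound for $w_r$, this proves Property E. The left side of \eqref{E} is also at
most $E^x[\tau_D\wedge L\Phi(r)]\le L\Phi(r)w_r(x)$, which gives the lower
bound in \eqref{wsmooth}.
\end{proof}

\section{Estimates and comparability of the Green functions}

We begin with the lower bound. For a scale $s\le1$ let $K_k^s$ be the part of
$K_k$ in which all the scales $r_i$ and the lengths of all jumps are at most
$s$. Then $K_k^1=K_k$. Put $\mu_\rho=\nu_\rho-\nu_{2\rho}$. Consider a chain
with $k\ge1$ jumps, the longest of which has length in $(\rho,2\rho]$. Each
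$r_i$ is smaller than the length of an adjacent jump, so $r_i\le\rho$. Cutting
the chain at all jumps longer than $\rho$, we get
\begin{equation}\label{split}
K_k^s\le\sum_{\rho\le s/2}\ \sum_{n=1}^k\ \sum_{k_0+\dots+k_n=k-n}
K^\rho_{k_0}\,\mu_\rho\,K^\rho_{k_1}\cdots\mu_\rho\,K^\rho_{k_n}.
\end{equation}

\begin{prop}\label{lower}
If Property E holds, then $K_k^s\le C(k)\,G^s$ for $k\ge0$ and $s\le1$.
\end{prop}

\begin{proof}
Let $|x-y|<r$. Any $u\in F(x,r)$ and $v\in F(y,r)$ satisfy \eqref{pair}. By
the Chapman--Kolmogorov equation, Lemma \ref{interior} and \eqref{E},
\begin{align}
\int_{T_r}^{T_r+2L\Phi(r)}p_r(t,x,y)\,dt
&\ge\frac1{L\Phi(r)}\int_0^{L\Phi(r)}\!\!\!\int_0^{L\Phi(r)}
p_r(t+T_r+t',x,y)\,dt\,dt'\notag\\
&\ge c\,g_r(x,y).\label{window}
\end{align}
By \eqref{scaling}, the time intervals on the left have bounded overlap as $r$
runs over the scales. Since $p_r\le p_s$, summation over $r\le s$ proves the
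case $k=0$. For $k\ge1$, induction and \eqref{split} give
\[K_k^s\le C\sum_{\rho\le s/2}\ \sum_{n\ge1}G^\rho(\mu_\rho G^\rho)^n\le C\,G^s.\]
The last step follows by iterating
$G^{2\rho}=G^\rho+\sum_{n\ge1}G^\rho(\mu_\rho G^\rho)^n$, which is
\eqref{gseries}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

The lower bound and \eqref{wsmooth} follow from Proposition \ref{lower} and
Lemmas \ref{Econe} and \ref{Esmooth}. We prove the upper bound for every
bounded Lipschitz domain, using only \textbf{P}.

Fix $x,y\in D$. For $n\ge0$ and $\mathbf z=(z_1,\dots,z_n)\in(\Rd)^n$ put
$x_j=x+z_1+\dots+z_j$ and
\[\Delta(\mathbf z)=|x_n-y|\vee\max_{0\le j\le n}\dist(x_j,D).\]
Write $[z]$ for the unit mass at $z$, and let
\[J_r(\mathbf z)=\int_{\Phi(r/2)<t_0+\dots+t_n\le\Phi(r)}
\big(p_r(t_0)[z_1]p_r(t_1)\cdots[z_n]p_r(t_n)\big)(x,y)\,dt_0\dots dt_n.\]

\begin{lem}\label{onepath}
For $r\le1$ and $n\ge0$,
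\[J_r(\mathbf z)\le\frac{C^{n+1}}{n!}\,\Phi(r)^{n+1}r^{-d}\,
w_r(x)w_r(y)\,e^{-\Delta(\mathbf z)/r}.\]
\end{lem}

\begin{proof}
Let $\hat p(t,u,v)=p_r(t,u,v)e^{|u-v|/r}$ and $m_t(u)=\int\hat p(t,u,v)dv$.
We have $\hat p(t+t')\le\hat p(t)\hat p(t')$ as kernels. For
$t'\le t\le\Phi(r)$, Lemma \ref{free} gives $m_t\le C$, and hence
$m_t\le Cm_{t'}$. Averaging over $t'$ and using Lemma \ref{weights}(d), we get
$m_t\le C(\Phi(r)/t)w_r$. Splitting $t$ into three equal parts, we obtain
\begin{equation}\label{phat}
\hat p(t,u,v)\le C\,(\Phi(r)/t)^{2+d/a}\,r^{-d}\,w_r(u)w_r(v),
\qquad t\le\Phi(r).
\end{equation}

In the integral defining $J_r$, all intermediate points lie in $D$ and the
last point is $y$. So the lengths of the $n+1$ displacements made by the
kernels $p_r$ add up to at least $\Delta(\mathbf z)$. We may therefore replace
each $p_r$ by $\hat p$ and extract the factor $e^{-\Delta(\mathbf z)/r}$.

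Some $t_j$ is at least $\Phi(r)/(4n+4)$. We treat each $j$ separately. By
\eqref{phat} the $j$-th factor is at most $C(n+1)^{2+d/a}r^{-d}$, multiplied
by $w_r(x)$ if $j=0$ and by $w_r(y)$ if $j=n$. If $j>0$, the factors to its
left integrate in space to at most $C^jm_{t_0}(x)$, and integration in $t_0$
gives $C^{j+1}\Phi(r)w_r(x)$ by Lemma \ref{weights}(d). If $j<n$, by symmetry
the factors to its right give $C^{n-j+1}\Phi(r)w_r(y)$ after integration in
$t_n$. The remaining $i\ge n-1$ time variables range over a simplex of volume
$\Phi(r)^i/i!$. The powers of $n+1$ are absorbed in $C^{n+1}$.
\end{proof}

Recall that $N>d/a$. Put $\gamma=\kappa/12$, and fix a scale $\varepsilon$ with
$(N+1)\varepsilon<r_*$. For a scale $s<\varepsilon$ we call
$\mathbf z=(z_1,\dots,z_k)$ \emph{$s$-admissible} if $0\le k\le N$, all
$|z_i|$ belong to $(s,\varepsilon]$, and $\Delta(\mathbf z)\le\gamma s$.
Define
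\[H_s(x,y)=\frac{\Phi(s)}{s^d}\,w_s(x)w_s(y)\sum_{k=0}^N\Phi(s)^k\,
\nu^{\otimes k}\{\mathbf z:\mathbf z\text{ is $s$-admissible}\}.\]
An admissible chain may leave $D$, but it can be pushed inside.

\begin{lem}\label{push}
$H_s\le C\sum_{k=0}^Ng_s(\nu_s\,g_s)^k$.
\end{lem}

\begin{proof}
The term $k=0$ is at most $g_s$. Let $k\ge1$, let $\mathbf z$ be
$s$-admissible, and let $e$ correspond to $x$ in \eqref{cone}. Each $x_j$ is
within $\gamma s$ of a point $u_j\in\overline D\cap B(x,r_*)$, and
$B(u_j+se/4,3\gamma s)\subset D$. Hence $\delta_D(x_j+v)\ge\gamma s$ for all
$v\in W=B(se/4,\gamma s)$.

In $(g_s[z_1]g_s\cdots[z_k]g_s)(x,y)$ restrict the starting point of the
$j$-th jump to $x_{j-1}+W$. Then all $k+1$ local moves are shorter than $s$.
By Lemma \ref{weights}(b), $w_s\ge c$ at both ends of every jump. Thus
\[(g_s[z_1]g_s\cdots[z_k]g_s)(x,y)\ge
c\,(\Phi(s)s^{-d})^{k+1}|W|^k\,w_s(x)w_s(y).\]
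It remains to integrate in $\mathbf z$.
\end{proof}

By \eqref{gseries},
$G_D=\sum_{m\ge0}G^\varepsilon(\nu_\varepsilon G^\varepsilon)^m$. The main
step is the following estimate of all the terms except those with
$1\le m\le N$.

\begin{prop}\label{reduction}
We have
\[G^\varepsilon+\sum_{m>N}G^\varepsilon(\nu_\varepsilon G^\varepsilon)^m
\le C\Big(g_1+\sum_{s<\varepsilon}H_s\Big).\]
\end{prop}

\begin{proof}
The left side is the integral in $t$ of a part of the expansion
\eqref{series} of $p_1(t)$ in terms of $p_\varepsilon$. Put
$t_*=\Phi(\varepsilon)/3$. By the Chapman--Kolmogorov equation and Lemma
\ref{weights}(a), the times $t>\Phi(\varepsilon)$ contribute at most
\[P^x(\tau_D>t_*)\,P^y(\tau_D>t_*)\,\sup p_1(t_*,\cdot,\cdot)\,
\sup\nolimits_uE^u\tau_D\le C\,g_1(x,y).\]
For the times $\Phi(r/2)<t\le\Phi(r)$, where $r\le\varepsilon$, we expand
$p_\varepsilon$ further in terms of $p_r$. Their contribution equals
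\begin{equation}\label{contribution}
\sum_{n\ge0}\int_{\mathcal Z_n}J_r(\mathbf z)\,\nu_r^{\otimes n}(d\mathbf z),
\end{equation}
where $\mathcal Z_n$ consists of the $n$-tuples having either no entry, or
more than $N$ entries, longer than $\varepsilon$.

\emph{Step 1. We assign a scale $s(\mathbf z)\in[r,\varepsilon]$ to each
$\mathbf z\in\mathcal Z_n$.} Let $b$ be the largest of $r$,
$\Delta(\mathbf z)$ and the length of the $(N+1)$-th longest entry (zero if
$n\le N$). Let $s_0$ be the scale in $[(n+1)b,2(n+1)b)$. Fix a scale
$\Lambda\ge(N+1)/\gamma$. At most $N$ entries are longer than $b$. So one of
the intervals $(\Lambda^is_0,\Lambda^{i+1}s_0]$, $0\le i\le N$, contains no
$|z_j|$. Let $s^*$ be the right end of the first such interval. Then
\begin{equation}\label{gap}
\Delta(\mathbf z)+\sum_{j:\,|z_j|\le s^*}|z_j|\le(n+1)b+Ns^*/\Lambda
\le\gamma s^*.
\end{equation}
Put $s=s(\mathbf z)=s^*\wedge\varepsilon$. If $s<\varepsilon$, then
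$b<\varepsilon$, so no entry is longer than $\varepsilon$. In this case
\eqref{gap} shows that the entries longer than $s$, taken in their original
order, form an $s$-admissible tuple. In every case,
\begin{equation}\label{sprime}
b\ge s',\qquad\text{where }s'=\frac{s}{2\Lambda^{N+1}(n+1)}.
\end{equation}

\emph{Step 2. Large values of $s(\mathbf z)$ are unlikely.} Fix
$s\in[r,\varepsilon]$ and put $\lambda=\Phi(r)/\Phi(s)\in[(r/s)^2,1]$. If
$s<\varepsilon$, fix the set $I=\{j:|z_j|>s\}$, which has $k\le N$ elements,
and fix the entries $z_j$, $j\in I$. If $s=\varepsilon$, put $I=\emptyset$ and
$k=0$. We claim that
\begin{equation}\label{rare}
\int e^{-\Delta(\mathbf z)/r}\prod_{j\notin I}\Phi(r)\nu_r(dz_j)
\le C^{n+1}\lambda^{N+1-k},
\end{equation}
where the integral is over the $\mathbf z\in\mathcal Z_n$ with these data and
with $s(\mathbf z)=s$. The measure $\Phi(r)\nu_r$ has mass at most one. On the
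set where $r\vee\Delta(\mathbf z)\ge s'$ we have
\[e^{-\Delta(\mathbf z)/r}\le e^{1-s'/r}\le C(r/s')^{2N+2}
\le C(n+1)^{2N+2}\lambda^{N+1}.\]
Elsewhere, by \eqref{sprime}, at least $N+1-k$ entries with indices outside
$I$ have length at least $s'$. These indices can be chosen in at most $2^n$
ways, and each of them gives the factor
\[\Phi(r)\,\nu\{|z|\ge s'\}\le\Phi(r)/\Phi(s')\le C(n+1)^2\lambda.\]
This proves \eqref{rare}.

\emph{Step 3. Summation.} By \eqref{scaling} and Lemma \ref{weights}(a),
\[\Phi(r)r^{-d}w_r(x)w_r(y)\le C\lambda^{-1-d/a}\,\Phi(s)s^{-d}w_s(x)w_s(y).\]
Insert this and \eqref{rare} in the bound of Lemma \ref{onepath}. The entries
with indices in $I$ are integrated over the $s$-admissible tuples against
$\Phi(r)^k\nu^{\otimes k}=\lambda^k\Phi(s)^k\nu^{\otimes k}$. There are at
most $2^n$ sets $I$, and the sum over $n$ converges because of the factor
$1/n!$. Hence the part of \eqref{contribution} where $s(\mathbf z)=s$ is at
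most
\[C\lambda^{N-d/a}H_s(x,y)\quad\text{if }s<\varepsilon,\qquad
C\lambda^{N-d/a}g_1(x,y)\quad\text{if }s=\varepsilon.\]
Finally, $\sum_{r\le s}(\Phi(r)/\Phi(s))^{N-d/a}\le C$, since $N>d/a$.
\end{proof}

It remains to bound $G^\varepsilon(\nu_\varepsilon G^\varepsilon)^m$ for
$0\le m\le N$. By Proposition \ref{reduction} and Lemma \ref{push} we can
write $G^\varepsilon=G'+G''$, where $0\le G',G''\le G_D$ and
\[G'\le Cg_1,\qquad G''\le C\sum_{s<\varepsilon}\sum_{k=0}^Ng_s(\nu_s\,g_s)^k.\]
Expand the product. The measure $\nu_\varepsilon$ is finite and symmetric, and
$\int G_D(u,v)dv\le Cw_1(u)\le C$. So every term containing a factor $G'$ is
at most $Cw_1(x)w_1(y)\le CK_0(x,y)$. In the term
$G''(\nu_\varepsilon G'')^m$ we use $\nu_\varepsilon\le\nu_{s\vee s'}$ for
$s,s'<\varepsilon$. This term is then bounded by a constant times the sum of
the $K_k$ with $k\le m+(m+1)N\le N(N+2)$. The proof of Theorem \ref{main1} is
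complete. \qed

\subsection{Proofs of Theorems \ref{main2} and \ref{main3}}

\begin{proof}[Proof of Theorem \ref{main2}]
The process $Y_t$ satisfies \textbf{P} with the same $a$, and
$\Phi^Y\approx\Phi^X$ on $(0,1]$. By \eqref{wsmooth}, $g_r^Y\approx g_r^X$
uniformly in $r\le1$. Hence $K_k^Y\le C(k)K_k^X$. Only finitely many $k$
occur in Theorem \ref{main1}, so $G^Y_D\le CG^X_D$. If the Gaussian parts and
the L\'evy measures are comparable, then $\psi^Y\approx\psi^X$, and the roles
of the processes can be exchanged.
\end{proof}

We now determine when the chains with jumps can be omitted.

\begin{lem}\label{absorb}
Assume that for some $\theta>0$,
\begin{equation}\label{theta}
\Phi(r)w_r\le C\,(\Phi(r)/\Phi(s))^\theta\,\Phi(s)w_s,\qquad r\le s\le1,
\end{equation}
and that for $0<|v|<\diam D$,
\begin{equation}\label{Ktheta}
\sum_{r\le|v|/2}\Big(\frac{\Phi(r)}{\Phi(|v|)}\Big)^{2\theta}
\frac{\nu(B(v,r))}{r^d}\le\frac{C}{|v|^d\,\Phi(|v|)}.
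\end{equation}
Then $K_k\le C(k)K_0$ for every $k$.
\end{lem}

\begin{proof}
Fix a scale $M\ge1$. Let $\rho\le1$, $s=M\rho\wedge1$ and $v=y-x$. Since
$w_r\le1$,
\[(g_r[z]g_{r'})(x,y)\le C\,\Phi(r)w_r(x)\,\Phi(r')w_{r'}(y)\,
(r\vee r')^{-d}\,\ind_{\{|v-z|<2(r\vee r')\}}.\]
We apply \eqref{theta} and sum over the smaller of $r,r'$. This gives
\[(K_0^s\mu_\rho K_0^s)(x,y)\le C\,\Phi(s)^2w_s(x)w_s(y)
\sum_{r\le s}\Big(\frac{\Phi(r)}{\Phi(s)}\Big)^{2\theta}
\frac{\mu_\rho(B(v,2r))}{r^d}.\]
The last sum vanishes unless $|v|<4M\rho$. Its terms with $r\ge\rho/8$ add up
to at most $C\rho^{-d}/\Phi(\rho)$. Those with $r\le\rho/16$ vanish unless
$\rho/2<|v|<3\rho$, and then \eqref{Ktheta} gives the same bound. Therefore
\begin{equation}\label{threeG}
K_0^{M\rho\wedge1}\,\mu_\rho\,K_0^{M\rho\wedge1}\le C(M)\,g_{4M\rho\wedge1}.
\end{equation}
We show by induction that $K_k^s\le CK_0^{M_ks\wedge1}$ for all $s\le1$, where
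$M_0=1$ and $M_k=4^kM_{k-1}$. In each term of \eqref{split} apply the
induction hypothesis, and then apply \eqref{threeG} $n$ times. We get
\[K_k^s\le C\sum_{\rho\le s/2}g_{M_k\rho\wedge1}\le CK_0^{M_ks\wedge1}.\qedhere\]
\end{proof}

\begin{prop}\label{kato}
Let $d\ge2$ and assume \textbf{P}. Then $G_D\approx K_0$ for all bounded
$C^{1,\beta}$ domains if and only if this holds for all balls, and if and only
if for every $M>0$,
\begin{equation}\label{K}
\sup_{0<|v|<M}\;|v|^d\sum_{r\le|v|/2}\frac{\Phi(r)}{r^d}\,\nu(B(v,r))<\infty.
\end{equation}
\end{prop}

\begin{proof}
In a $C^{1,\beta}$ domain, \eqref{wsmooth} gives \eqref{theta} with
$\theta=1/2$. For this $\theta$, \eqref{K} implies \eqref{Ktheta}. So
\eqref{K} is sufficient, by Lemma \ref{absorb} and Theorem \ref{main1}.

For the converse, after a dilation it is enough to assume $G_D\le CK_0$ for
$D=B(0,1/4)$ and to prove \eqref{K} with $M=1/4$. By Proposition \ref{lower},
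$K_1\le CK_0$. Let $0<|v|<1/4$, let $e$ be a unit vector orthogonal to $v$,
and let $\delta>0$ be small. Choose $t\ge1/5$ so that the points $x=-v/2-te$
and $y=v/2-te$ lie in $D$ at distance $\delta$ from $\partial D$. For a scale
$r\le|v|/2$ we have $|x+re/4|^2\le|x|^2-r/12$. Hence
$B(x+re/4,r/6)\subset D$, and the same holds for $y$. Consider the jumps
$z\in B(v,r/16)$ made from $B(x+re/4,r/16)$. They are longer than $r$, and
$\delta_D\ge r/24$ at both of their ends. Thus for $\delta\le r\le|v|/2$,
\[(g_r\nu_rg_r)(x,y)\ge c\,\frac{\Phi(r)^2}{r^d}\,w_r(x)w_r(y)\,\nu(B(v,r/16))
\ge c\,\Phi(\delta)\frac{\Phi(r)}{r^d}\,\nu(B(v,r/16)).\]
On the other hand, $K_0(x,y)\le C\Phi(\delta)|v|^{-d}$ by \eqref{wsmooth}. Sum
over $r$, divide by $\Phi(\delta)$ and let $\delta\to0$. This bounds the part
of the sum in \eqref{K} with $r\le|v|/32$ by $C|v|^{-d}$. The four remaining
terms are bounded in the same way by \eqref{pruitt}.
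\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $\psi(\xi)\approx|\xi|^\alpha$ for $|\xi|\ge1$, then \textbf{P} holds and
$\Phi(r)\approx r^\alpha$ on bounded intervals. Since $d>\alpha$, Fubini's
theorem and \eqref{pruitt} show that \eqref{K} is then equivalent to the
integral condition in (c). The process $\til X_t$ satisfies (c). So (c) gives
$G_D\approx K_0\approx\til K_0\approx\til G_D$, which is (a). Clearly (a)
implies (b).

Now let $X_t$ be any symmetric L\'evy process satisfying (b). It suffices to
prove that $\psi(\xi)\approx|\xi|^\alpha$ for large $|\xi|$. Indeed, this
extends to $|\xi|\ge1$, because $\psi$ then has no nonzero roots. The function
$G_D(x,\cdot)$ of Section 2 is lower semicontinuous, so the bound
$G_D\le C\til G_D\le CK_0$ holds for it everywhere, even if (b) is assumed
only almost everywhere in $y$. The proof of Proposition \ref{kato} then gives
(c).

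Let $B=B(0,1)$. We have $\til G_B(x,y)\le C|x-y|^{\alpha-d}$, and
$\til G_B(0,y)\ge c|y|^{\alpha-d}$ for $|y|\le1/2$. Given a large $\xi$, put
\[r=2\pi/|\xi|,\quad W=\{y\in B(0,r):\cos\xi\cdot y\le0\},\quad
u(x)=E^x\int_0^{\tau_B}\ind_W(X_t)\,dt.\]
By (b), $u(0)\ge cr^\alpha$, and
$u\le Cr^\alpha(\ind_{B(0,Mr)}+M^{\alpha-d})$ for every $M\ge2$. Fix $M$,
independent of $\xi$, such that
\[u\le Cr^\alpha\ind_{B(0,Mr)}+u(0)/4.\]
By the strong Markov property, $u(0)\le E^0\tau_{B(0,Mr)}+u(0)/4$. So
\eqref{pruitt} gives $\Phi(Mr)\ge cr^\alpha$, and hence
$\psi(\xi)\le C|\xi|^\alpha$.

Next, $P^0(X_t\in W)\le E^0(1-\cos\xi\cdot X_t)\le t\psi(\xi)$. By the Markov
property at time $t$,
\[u(0)\le t^2\psi(\xi)+Cr^\alpha P^0(|X_t|<Mr,\ t<\tau_B)+u(0)/4.\]
We average over $t\in(0,T)$ and use (b) again:
\[\tfrac34u(0)\le T^2\psi(\xi)+Cr^\alpha(Mr)^\alpha/T.\]
Taking for $T$ a large fixed multiple of $r^\alpha$, we get
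$\psi(\xi)\ge c|\xi|^\alpha$.
\end{proof}

\begin{rem}\label{thetarem}
Property E implies \eqref{theta} for some $\theta>0$. To see this, let
$m(t)=E^x[\tau_D\wedge t]$. By \eqref{cone} and Lemma \ref{weights}(b),
$\int g_r(x,y)dy\ge c\,m(\Phi(r))$. Integrating \eqref{window} in $y$ gives
\[m(T_r+2L\Phi(r))-m(T_r)\ge c\,m(\Phi(r))\ge c\,m(T_r).\]
So $m(Ct)\ge(1+c)m(t)$ for small $t$, and \eqref{theta} follows by iteration.
Consequently, in both cases of Theorem \ref{main1} we have $G_D\approx K_0$
whenever $\nu(dz)\le C|z|^{-d}\Phi(|z|)^{-1}dz$ on $B(0,2\diam D)$. This bound
holds for every isotropic unimodal process.
\end{rem}

\subsection{Proof of Theorem \ref{main4}}

Here we work under the assumptions of Theorem \ref{main4}, with
$\varrho\le\alpha$ without loss of generality. They are preserved by a
dilation combined with a linear change of time, so we keep $R=1$. Condition
\textbf{P} holds, $A=0$, and $\Phi(r)\approx r^\alpha$ for $r\le1$. The
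exponents $\psi^{(\delta)}(\xi)=\delta^\alpha\psi(\xi/\delta)$ satisfy
\begin{equation}\label{symbol}
\big|\psi^{(\delta)}(\xi)-|\xi|^\alpha\big|\le C\delta^\varrho(1+|\xi|)^\alpha,
\qquad0<\delta\le1.
\end{equation}
Hence their L\'evy measures $\nu^{(\delta)}=\delta^\alpha\nu(\delta\,\cdot)$
converge vaguely on $\Rd\setminus\{0\}$ to $\til\nu$ as $\delta\to0$
\cite[Theorem 8.7]{Sa}. In particular \textbf{C} holds.

We first compare the exit times from domains of small diameter. By the
\emph{shape} of a Lipschitz domain $\Omega$ we mean an upper bound for its
Lipschitz constant and a lower bound for the ratio of its localization radius
to its diameter. Let $v(x)=E^x\til\tau_\Omega$. We use the following known
estimates, whose constants depend only on $d$, $\alpha$ and the shape. There
are $0<\gamma_1\le\gamma_2<\alpha$, $\gamma_1\le1$, such that for
$x,y\in\Omega$ and $\rho=\delta_\Omega(x)\vee\delta_\Omega(y)\vee|x-y|$,
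\begin{equation}\label{growth}
v(y)\le C\,v(x)\Big(\frac{\delta_\Omega(y)}\rho\Big)^{\gamma_1}
\Big(\frac\rho{\delta_\Omega(x)}\Big)^{\gamma_2}.
\end{equation}
This combines the Harnack inequality with the boundary decay, Carleson and
growth estimates of \cite[Lemmas 3--5]{B1}, applied to the truncated Green
function, which is comparable to $v$ by \cite[Lemma 17]{J}. The explicit
formulas for the mean exit time and the Poisson kernel of a ball give
\begin{equation}\label{deriv}
c\,\delta_\Omega^\alpha\le v\le C(\diam\Omega)^\alpha,\qquad
|\nabla^kv|\le C\,v\,\delta_\Omega^{-k}\quad\text{in }\Omega,\quad k\le3.
\end{equation}
We denote generators by $\gen$. We have $\til\gen v=-1$ in $\Omega$.

\begin{lem}\label{small}
For each shape there is $R_0>0$ such that $\diam\Omega\le R_0$ implies
\[\tfrac12E^x\til\tau_\Omega\le E^x\tau_\Omega\le2E^x\til\tau_\Omega,
\qquad x\in\Omega.\]
\end{lem}

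\begin{proof}
Fix $x\in\Omega$ and put $\delta=\delta_\Omega(x)\le R_0\le1$. We claim that
for some $q>0$,
\begin{equation}\label{approx}
|\gen v(x)+1|\le C\,\delta^{q-\alpha}v(x).
\end{equation}
Let $f(z)=v(x+\delta z)/v(x)$, and let $\gen^{(\delta)}$ be the generator with
exponent $\psi^{(\delta)}$. We have to show that
$|(\gen^{(\delta)}-\til\gen)f(0)|\le C\delta^q$. The function $f$ vanishes for
$|z|\ge1/\delta$. Both $\nu^{(\delta)}$ and $\til\nu$ integrate
$1\wedge(|z|^2/s^2)$ to at most $Cs^{-\alpha}$ for $s\le1/\delta$.

By \eqref{growth} and \eqref{deriv}, $f(z)\le C(1+|z|)^{\gamma_2}$, and the
$C^3$ norm of $f$ on $B(0,1/2)$ is bounded. Moreover, for $M\ge2$,
\[|f(z)-f(z')|\le CM^{\gamma_2}|z-z'|^{\gamma_1},\qquad z,z'\in B(0,3M).\]
Here we use \eqref{growth} directly if
$\delta_\Omega(x+\delta z)\le2\delta|z-z'|$, and the gradient bound otherwise.

Let $f_1=f\chi(\cdot/M)$, where $\chi$ is a smooth cut-off equal to $1$ on
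$B(0,1)$ and supported in $B(0,2)$. Let $f_2$ be a standard mollification of
$f_1$ with radius $h<1/8$. For either generator, the value at $0$ is bounded
in absolute value by $CM^{\gamma_2-\alpha}$ on $f-f_1$, and by
$CM^{\gamma_2}h^{\gamma_1}$ on $f_1-f_2$. For the second bound, note that
$|f_1-f_2|\le CM^{\gamma_2}h^{\gamma_1}$ everywhere and
$|\nabla^2(f_1-f_2)|\le Ch$ on $B(0,1/4)$. By \eqref{symbol} and Fourier
inversion,
\[|(\gen^{(\delta)}-\til\gen)f_2(0)|\le C\delta^\varrho\|f_1\|_1h^{-d-\alpha}
\le C\delta^\varrho M^{d+\gamma_2}h^{-d-\alpha}.\]
Take $h=\delta^{\varrho/(2d+2\alpha)}$, and let $M$ be a sufficiently small
negative power of $\delta$. For small $R_0$ this proves \eqref{approx}.

We now correct $v$ by a higher power, in the spirit of the barriers of
\cite{BBC}. Let $p=q/(2\alpha)$ and $F_\pm(t)=t\pm t^{1+p}$. If $R_0$ is
small, then $1/2\le F_\pm'\le2$ on the range of $v$. We have
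\begin{multline*}
\gen(F_\pm\circ v)(x)=F_\pm'(v(x))\,\gen v(x)\\
+\int\big[F_\pm(v(x+z))-F_\pm(v(x))-F_\pm'(v(x))(v(x+z)-v(x))\big]\nu(dz).
\end{multline*}
The integrand is nonnegative for the convex $F_+$ and nonpositive for the
concave $F_-$. It equals $\pm p\,v(x)^{1+p}$ when $x+z\notin\Omega$. The set
$\Omega^c\cap B(x,2\delta)$ contains a ball of radius $c\delta$. So vague
convergence and a finite covering give $\nu(\Omega^c-x)\ge c\delta^{-\alpha}$
for small $R_0$. By \eqref{deriv}, the absolute value of the integral is at
least $c\,\delta^{q/2-\alpha}v(x)$. For small $R_0$ this exceeds twice the
right side of \eqref{approx}. Therefore
\[\gen(F_-\circ v)\le-1/2,\qquad\gen(F_+\circ v)\ge-2\qquad\text{in }\Omega.\]
Let $\tau_n$ be the exit time from $\{\delta_\Omega>1/n\}$. Dynkin's formula
gives
\[E^x\tau_n\le2v(x),\qquad
v(x)\le2E^x\tau_n+\sup\{F_+(v(y)):\delta_\Omega(y)\le1/n\}.\]
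The supremum tends to $0$ by \eqref{growth}, and $\tau_n\uparrow\tau_\Omega$
by quasi-left continuity.
\end{proof}

We can now show that
\begin{equation}\label{wcomp}
w_r(x)\approx\til w_r(x),\qquad x\in D,\quad r\le1.
\end{equation}
There is $R_1\ge1$ such that for $Q\in\partial D$ and small $r$ one can find a
Lipschitz domain $\Omega$, of shape independent of $Q$ and $r$, with
\[D\cap B(Q,r/R_1)\subset\Omega\subset D\cap B(Q,r),\]
see \cite{B1}. By Lemma \ref{weights}(a),(b) it is enough to consider small
$r$ and points $x$ with $|x-Q|<r/(2R_1)$ for some $Q\in\partial D$. Lemma
\ref{weights}(c) gives $\Phi(r)w_r(x)\le CE^x\tau_\Omega$. The reverse
inequality follows from \eqref{cut} and \eqref{pruitt}. The same holds for
$\til X_t$, so Lemma \ref{small} yields \eqref{wcomp}. For $r=1$ we obtain
$E^x\tau_D\approx E^x\til\tau_D$.

The process $\til X_t$ satisfies \textbf{C}. By Remark \ref{thetarem}, the
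weights $\til w_r$ satisfy \eqref{theta} with some $\theta=\theta(D,\alpha)$,
and by \eqref{wcomp} so do the weights $w_r$. Put $\eta=\alpha\theta$. Then
\eqref{frostman} implies \eqref{Ktheta}, and $\til\nu$ satisfies
\eqref{frostman} as well. Theorem \ref{main1}(ii), Lemma \ref{absorb} and
\eqref{wcomp} give
\[G_D\approx K_0\approx\til K_0\approx\til G_D,\]
which proves Theorem \ref{main4}. \qed

\end{document}
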